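\documentclass[reqno,a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Df}{(-\Delta)^{s}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}

\title{The singular set\\ in the parabolic fractional obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

The holder of an American option must decide, at every instant before expiration, whether to exercise it. Suppose that the logarithms of the prices follow a rotationally symmetric stable process, and neglect drift and interest. Then the value $u$ of an option with payoff $\psi$, as a function of the time $t$ left to maturity, solves
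\begin{equation}\label{eq:main}
\left\{
\begin{array}{ll}
\min\{u_t+\Df u,\,u-\psi\}=0&\text{on }(0,\infty)\times\R^n,\\
u(0)=\psi&\text{on }\R^n,
\end{array}
\right.\qquad s\in(0,1)
\end{equation}
(see \cite{CT}). It is optimal to exercise on the contact set $\{u=\psi\}$, so the strategy of the holder is determined by the free boundary $\p\{u>\psi\}$. Equation \eqref{eq:main} is also an integrated form of the one-phase fractional Stefan problem \cite{dTEV}, with $u_t$ as the temperature and the contact set as the ice.

Caffarelli and Figalli \cite{CF} proved that $u$ is $C^{1+s}$ in space and that $u_t$ is H\"older continuous, and they pointed to the free boundary as the next problem. Its \textit{regular} part has since been studied in three regimes:
\begin{enumerate}
\item[-] $s>1/2$: Barrios, Figalli and Ros-Oton \cite{BFR} showed that, at a free boundary point, either $u-\psi$ grows like $r^{1+s}$ and the free boundary is $C^{1,\alpha}$ nearby, or $u-\psi=O(r^{2-\e})$ for all $\e>0$. In the first case Kukuljan \cite{Kuk} obtained $C^{2,\alpha}$ regularity.
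\item[-] $s=1/2$: Figalli, Ros-Oton and Serra \cite{FRS} proved a similar dichotomy, in which the growth at regular points depends on the speed of the free boundary.
\item[-] $s<1/2$: Ros-Oton and Torres-Latorre \cite{RT} showed that $u$ is $C^{1,1}$ and that the free boundary is a $C^{1,\alpha}$ graph $t=\tau(x)$. The singular points are the critical points of $\tau$, and at almost every time they form an $\HH^{n-1}$-null set.
\end{enumerate}

Singular points cannot be avoided, since they appear whenever a component of the contact set splits or disappears. To our knowledge, no result on the structure of the singular set is available for any value of $s$. Even for analytic obstacles, the results above do not exclude that at some time the free boundary has positive Lebesgue measure.

Much more is known for related problems. In the stationary fractional obstacle problem, the points where the contact set has zero density were described by Garofalo and Petrosyan \cite{GP} and by Garofalo and Ros-Oton \cite{GR}. Focardi and Spadaro \cite{FS1,FS2} proved that, for analytic obstacles, the whole stationary free boundary is rectifiable with locally finite Minkowski content. In the classical Stefan problem the singular set has parabolic dimension at most $n-1$ \cite{FRS2}. See \cite{DGPT,BDGP,CCT} for parabolic thin obstacle problems, which are not equivalent to \eqref{eq:main}. All these works rest on monotonicity formulas of Almgren, Weiss or Monneau type and, as stressed in \cite{BFR}, no such formula is known for \eqref{eq:main}.

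\medskip
In this paper we describe the singular set of \eqref{eq:main} \textit{in every dimension and for every $s\in(0,1)$}. For analytic obstacles we prove that the singular points of all times together form an $(n-1)$-rectifiable set with locally finite Minkowski content. The same holds for the whole free boundary at \textit{every} time. We also show that each singular point is of one of two kinds. Either $u-\psi$ has a unique blow-up $\frac a2(t-P(x))_+^2$, with $P$ a homogeneous polynomial, or the contact set is tangent to a hyperplane. The second kind never occurs for $s\le1/2$, and it does occur for $s>3/4$.

We use no monotonicity formula. The starting point is that, because of the jumps, the negative part of the space-time Hessian of $u-\psi$ is bounded by a multiple of $u_t$. This makes the time $\tau(x)$ at which $x$ leaves the contact set a semiconcave function. Near a critical point, its oscillation on a ball of radius $r$ is then either of order at least $r^{2s}$ at all small scales, or eventually much smaller. In the second case the time derivative dominates the diffusion, even when $s>1/2$, and $\tau$ behaves like a smooth function. In the first case $\tau$ turns out to be strictly concave in a cone of directions.

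\section{Description of the results and structure of the paper}

\subsection{Preliminary definitions}
We write
$$
Lg(x):=-\Df g(x)={\rm p.v.}\int_{\R^n}\bigl(g(y)-g(x)\bigr)K(x-y)\,dy,\qquad K(z)=c_{n,s}|z|^{-n-2s}.
$$
Throughout the paper
\begin{equation}\label{eq:psi}
\psi\in C^\infty(\R^n),\qquad \|D^i\psi\|_{L^\infty(\R^n)}<\infty\quad\text{for }0\le i\le4,
\end{equation}
and $u$ is the bounded solution of \eqref{eq:main}. We set
$$
\Omega:=\{u>\psi\},\qquad \Gamma:=\p\Omega\cap\{t>0\},\qquad \Gamma_t:=\{x:(t,x)\in\Gamma\},\qquad \Lambda_t:=\{u(t)=\psi\}.
$$
Note that $\p\Lambda_t\subset\Gamma_t$. Since $u$ is non-decreasing in time, $\Omega=\{t>\tau(x)\}$, where
$$
\tau(x):=\sup\{t\ge0:u(t,x)=\psi(x)\}\in[0,\infty]
$$
is the \textit{detachment time}. We let $G:=\{0<\tau<\infty\}$.

A point of $\Gamma$ is \textit{regular} if near it, after a rotation in $x$, $\Gamma$ is a graph $x_n=g(t,x_1,\dots,x_{n-1})$ with $g\in C^{1,\alpha}$ for some $\alpha>0$. The remaining points form the \textit{singular set} $\Sigma$. We denote by $S$ the projection of $\Sigma$ onto $\R^n$, and we call its elements singular points too.

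\subsection{The main results}
Our first theorem concerns the size of the free boundary and of its singular part.

\begin{theorem}\label{thm:size}
Let $n\ge1$ and $s\in(0,1)$. Assume that $\psi$ satisfies \eqref{eq:psi} and is real analytic in the open set $\{\Df\psi>0\}$. Then $\Sigma$ and all the sets $\Gamma_t$ are countably $(n-1)$-rectifiable. Moreover, for every compact set $\CC\subset(0,\infty)\times\R^n$ there is a constant $C$ such that, for all $\rho\in(0,1)$:
\begin{enumerate}
\item[(a)] $\Sigma\cap\CC$ can be covered by $C\rho^{1-n}$ cylinders of the form $(t-\rho^2,t+\rho^2)\times B_\rho(x)$;
\item[(b)] for every $t>0$, the set $\{x\in\Gamma_t:(t,x)\in\CC\}$ can be covered by $C\rho^{1-n}$ balls of radius $\rho$.
\end{enumerate}
In particular $\HH^{n-1}(\Sigma\cap\CC)<\infty$, and $\Lambda_t$ has locally finite perimeter for every $t>0$.
\end{theorem}

The assumption holds, for instance, if $\psi\in C_c^\infty(\R^n)$ is non-negative and analytic in $\{\psi>0\}$. When $n=1$, the theorem says that $\Sigma$ is locally finite. The proof rests on the following classification, which does not require analyticity.

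\begin{theorem}\label{thm:class}
Let $n\ge1$, $s\in(0,1)$, and assume \eqref{eq:psi}. Then $G$ is open, $\tau$ is $C^1$ and locally semiconcave in $G$, $\Gamma$ is the graph of $\tau|_G$, and $S=\{x\in G:\nabla\tau(x)=0\}$. At every $(t_0,x_0)\in\Sigma$ exactly one of the following holds.
\begin{enumerate}
\item[(i)] {\rm(Point of order $k$.)} There are an integer $k\ge2$, a homogeneous polynomial $P\not\equiv0$ of degree $k$, and $a,\alpha>0$, such that
$$
\tau(x_0+x)=t_0+P(x)+O(|x|^{k+\alpha})
$$
and, locally uniformly in $\R\times\R^n$ as $r\to0$,
\begin{equation}\label{eq:blowup}
r^{-2k}(u-\psi)(t_0+r^kt,x_0+rx)\to\frac a2\bigl(t-P(x)\bigr)_+^2 .
\end{equation}
All singular points near $x_0$ have order at most $k$. Those of order $k$ lie on a $C^{1,\alpha}$ manifold of dimension $\dim\{\xi\in\R^n:\p_\xi P\equiv0\}\le n-1$.
\item[(ii)] {\rm(Cusp point.)} There is $c>0$ such that $\inf_{B_r(x_0)}\tau\le t_0-cr^{2s}$ for all small $r$. Moreover, there is a unit vector $e$ with the following property: for every $\e>0$, in some ball around $x_0$, the set $\Lambda_{t_0}$ is contained in $\{|(x-x_0)\cdot e|\le\e|x-x_0|\}$ and $S$ is contained in an $\e$-Lipschitz graph over $e^\perp$.
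\item[(iii)] {\rm(Flat point.)} $\tau(x_0+x)=t_0+O(|x|^k)$ for every $k$.
\end{enumerate}
Case (ii) does not occur if $s\le1/2$.
\end{theorem}

\begin{theorem}\label{thm:flat}
Assume \eqref{eq:psi}, and let $\Sigma_\infty\subset\Sigma$ be the set of flat points.
\begin{enumerate}
\item[(a)] If $\psi$ is real analytic in $\{\Df\psi>0\}$, then $\Sigma_\infty=\emptyset$.
\item[(b)] In general $\Sigma_\infty$ is closed in $\Gamma$, and its projection onto the time axis has Hausdorff dimension zero. The set $\Sigma\setminus\Sigma_\infty$ and the time slices of $\Gamma\setminus\Sigma_\infty$ are countably $(n-1)$-rectifiable. The two covering estimates of Theorem \ref{thm:size} hold whenever $\CC\cap\Sigma_\infty=\emptyset$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:size} follows at once from Theorem \ref{thm:flat}. For $s\le1/2$ and analytic $\psi$, these results identify the blow-up at \textit{every} singular point. This is in contrast with the stationary problem, where \cite{FS1,FS2} classify the blow-ups outside a set of dimension $n-2$. Observe also that the scaling in \eqref{eq:blowup} is not that of the equation, and that the form of the limit does not depend on $s$.

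The examples in Section \ref{sect:examples} show that the dimension $n-1$ is optimal. They also show that Theorem \ref{thm:size} fails for $C^\infty$ obstacles, and that cusp points exist for every $s>3/4$. We do not classify the blow-ups at cusp points, and we do not know for which $s\in(1/2,3/4]$ such points can occur.

\subsection{Structure of the paper}
In Section \ref{sect:basic} we prove the semiconcavity of $\tau$ and some scale-invariant bounds on $u_t$. In Section \ref{sect:class} we approximate $\tau$ by polynomials, classify the singular points, and exclude flat points for analytic obstacles. Section \ref{sect:size} contains the covering argument and completes the proofs of the three theorems. Section \ref{sect:examples} is devoted to the examples. The appendix collects the standard facts about $\p_t-L$ that we use.

\section{Basic properties of solutions}\label{sect:basic}

We use the notation
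$$
v:=u-\psi,\qquad w:=u_t,\qquad f:=\Df\psi,\qquad m:=Lu=Lv-f .
$$
By \eqref{eq:psi}, $f$ is smooth and bounded together with its first and second derivatives. If $f\ge0$ then $u\equiv\psi$, so we assume that $f$ is negative somewhere. We rely on three known results.
\begin{enumerate}
\item[(A1)] $u$ is globally Lipschitz and $w\ge0$. The functions $w$ and $m$ are bounded and continuous on $(0,\infty)\times\R^n$, and $u(t)\in C^{1+s}(\R^n)$ locally uniformly in $t>0$ \cite[Theorem 2.1, Lemmas 3.2 and 3.3]{CF}.
\item[(A2)] $u$ is semiconvex in $(t,x)$ on $[0,\infty)\times\R^n$ \cite[Lemma 2.1]{BFR}. The proof there differentiates the penalized equation twice. It uses only \eqref{eq:psi} and is valid for every $s$; see also \cite[Section 2.2]{RT}.
\item[(A3)] If $s\ge1/2$ and $(t_0,x_0)\in\Sigma$, then $\sup_{B_r(x_0)}v(t_0)=O(r^{2-\e})$ for every $\e>0$. See \cite[Theorem 1.1]{BFR} for $s>1/2$ and \cite[Corollary 1.3]{FRS} for $s=1/2$.
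\end{enumerate}
By (A1), $v$ is $C^1$ for $t>0$ and the equation holds pointwise:
\begin{equation}\label{eq:pointwise}
w=m_+,\qquad v_t-Lv=-f+m_-,\qquad m\le0\ \text{ on }\{v=0\},\qquad m\ge0\ \text{ on }\Omega\cup\Gamma .
\end{equation}
Inside $\Omega$, $v$ is $C^2$, $w$ is smooth in $x$, and $w_t=Lw$ (see the appendix). Since $w=0$ outside $\Omega$, the maximum principle gives
\begin{equation}\label{eq:sub}
w(t)\le e^{(t-t')L}w(t')\qquad\text{for }0<t'<t.
\end{equation}

By Duhamel's formula $v(t)\ge-\int_0^te^{t'L}f\,dt'$, so $\tau=0$ on $\{f<0\}$. The strong maximum principle then gives $w>0$ in $(0,\infty)\times\{f<0\}$. We fix a closed ball $B^*\subset\{f<0\}$. In fact $w>0$ in all of $\Omega$: at a zero $(t,x)\in\Omega$ of $w$ we would have $Lw=w_t=0$, hence $w(t)\equiv0$.

For $0<t\le\tau(x)$ we have $m(t,x)=\int v(t,y)K(x-y)\,dy-f(x)$, and this expression is strictly increasing in $t$. Therefore, for $t>0$,
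\begin{equation}\label{eq:mzero}
\Lambda_t\subset\{f>0\},\qquad m_-\le f_+,\qquad \{\tau=t\}=\Lambda_t\cap\{m(t)=0\}.
\end{equation}
We fix once and for all a smooth function $\chi:\R^n\to[0,1]$ with $\chi(0)=0$ and $\chi=1$ outside $B_1$.

\subsection{Semiconcavity of the detachment time}
We first show that $w$ dominates every bounded subsolution which is non-positive on the contact set.

\begin{lemma}[Comparison with $u_t$]\label{lem:comp}
Let $0<t_1<t_2<T$ and $R>0$. Let $z$ be bounded and continuous on $[t_1,T]\times\R^n$, with $z\le1$ everywhere and $z\le0$ outside $\Omega$. Assume that $z_t-Lz\le1$ pointwise on $\{z>0\}$. Then $z\le Mw$ on $[t_2,T]\times B_R$, with $M$ independent of $z$.
\end{lemma}
\begin{proof}
Fix $(\bar t,\bar x)\in[t_2,T]\times B_R$ and consider
$$
g:=z-Mw-\chi(x-\bar x)-\frac{\bar t-t}{t_2-t_1}\qquad\text{on }[t_1,\bar t]\times\R^n.
$$
If $g(\bar t,\bar x)>0$, then $g$ has a positive maximum at some $(t',x')$ with $t'>t_1$, $|x'-\bar x|<1$ and $z(t',x')>0$. This point lies in $\Omega$, so there $g_t-Lg\le C$ with $C$ independent of $M$. On the other hand, at the same point,
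$$
g_t-Lg\ge\int_{B^*}\bigl(g(t',x')-g(t',y)\bigr)K(x'-y)\,dy\ge\int_{B^*}\bigl(Mw(t',y)-1\bigr)K(x'-y)\,dy .
$$
Since $w\ge c>0$ on $[t_1,T]\times B^*$, this is impossible for $M$ large.
\end{proof}

Estimates like the first one below were used in \cite{RT} for $s<1/2$, and in \cite{BFR} near regular points. The second one is the basis of our analysis.

\begin{proposition}\label{prop:semi}
For $X$ in a compact subset of $(0,\infty)\times\R^n$ and $Y\in\R^{1+n}$ small,
\begin{equation}\label{eq:key}
|\nabla v(X)|\le Cw(X),\qquad v(X+Y)+v(X-Y)-2v(X)\ge-C|Y|^2w(X).
\end{equation}
The set $G$ is open, $\Gamma$ is the graph of $\tau|_G$, and $\tau$ is locally Lipschitz and locally semiconcave in $G$.
\end{proposition}
\begin{proof}
Consider the functions
$$
\frac{v(t,x)-v(t,x+h)}{|h|},\qquad \frac{2v(X)-v(X+Y)-v(X-Y)}{|Y|^2}.
$$
They are non-positive outside $\Omega$, and uniformly bounded above by (A1) and (A2). By \eqref{eq:pointwise} they satisfy $z_t-Lz\le C\|f\|_{C^2}$ in $\Omega$. Hence \eqref{eq:key} follows from Lemma \ref{lem:comp}.

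By the first bound, $v$ is locally non-decreasing in all directions $(C,\xi)$ with $|\xi|\le1$. So near each of its points $\Gamma$ is a Lipschitz graph $t=\tau(x)$, and $G$ is open. Since $w>0$ in $\Omega$, for small $\eta>0$ the equation $v(\tau_\eta(x),x)=\eta$ defines a $C^2$ function on a fixed ball around any given point of $G$. We have $|\nabla\tau_\eta|\le C$, and $\tau_\eta\to\tau$ uniformly as $\eta\to0$. Differentiating twice along a unit vector $\xi$,
\begin{equation}\label{eq:level}
\p_{\xi\xi}\tau_\eta=-\frac{D^2_{t,x}v[\Xi,\Xi]}{w},\qquad \Xi=(\p_\xi\tau_\eta,\xi).
\end{equation}
By \eqref{eq:key} this gives $D^2\tau_\eta\le C$, and we let $\eta\to0$.
\end{proof}

\subsection{Scale-invariant bounds on $u_t$}
From now on we fix a compact set $G_0\subset G$. Constants may depend on $n,s,\psi$ and $G_0$, and all radii are at most a small constant $r_0$. We measure the oscillation of $\tau$ by
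$$
N(x,r):=\sup_{B_r(x)}|\tau-\tau(x)|.
$$
When working at a single point $x_0\in G_0$ we translate it to the origin, write $t_0=\tau(0)$, and set
$$
A(t,r):=\int_{\R^n}\frac{w(t,y)}{(r+|y|)^{n+2s}}\,dy,\qquad A(r):=A(t_0,r),\qquad I(r):=\int_{|y|>r}\frac{w(t_0,y)}{|y|^{n+2s}}\,dy.
$$
Clearly $I(r)\le CA(r)$. Also $A(t,r)\ge c>0$ for $t$ near $t_0$, because $w\ge c$ on $B^*$.

\begin{lemma}\label{lem:A}
Let $t,t'\in[t_0-r^{2s},t_0+r^{2s}]$. Then $cA(r)\le A(t,r)\le CA(r)$, and $w(t)\le Cr^{2s}A(r)$ in $B_{8r}$. Moreover, if $\phi\ge0$ satisfies $|D^i\phi(y)|\le r^{-i}(r+|y|)^{-n-2s}$ for $i\le2$, then
\begin{equation}\label{eq:timelip}
\Bigl|\int\bigl(w(t)-w(t')\bigr)\phi\Bigr|\le C\,\frac{|t-t'|}{r^{2s}}\,A(r).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:sub} and \eqref{eq:weight}, $\frac d{dt}\int w\phi\le\int wL\phi\le Cr^{-2s}A(t,r)$ in the sense of distributions. By \eqref{eq:key} and (A2), $w_t\ge-Cw$ in $B_1$ and $w_t\ge-C$ everywhere. Hence $\frac d{dt}\int w\phi\ge-CA(t,r)$.

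Taking for $\phi$ a multiple of $(r^2+|y|^2)^{-(n+2s)/2}$, Gronwall's lemma shows that $A(t,r)$ and $A(r)$ are comparable for $|t-t_0|\le2r^{2s}$. Then \eqref{eq:timelip} follows. The bound on $w$ follows from \eqref{eq:sub} with $t'=t-r^{2s}$ and the kernel estimate \eqref{eq:kernel2}.
\end{proof}

\begin{lemma}\label{lem:twosided}
Let $0<\omega\le r^{2s}$.
\begin{enumerate}
\item[(a)] If $\tau\ge t_0-\omega$ in $B_{8r}$, then $w\le C\omega A(r)$ and $v\le C\omega^2A(r)$ in $(0,t_0+2\omega]\times B_{4r}$.
\item[(b)] If $\tau\le t_0-\omega$ in a ball $B_{r/4}(y)\subset B_{2r}$, then $w(t_0)\ge c\,\omega A(r)$ and $v(t_0)\ge c\,\omega^2A(r)$ in $B_{r/8}(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_1:=t_0-\omega$.

(a) Both $v$ and $w$ vanish in $B_{8r}$ up to time $t_1$. For $t>t_1$, \eqref{eq:sub} and \eqref{eq:kernel2} give $w(t)\le C(t-t_1)A(t_1,r)$ in $B_{4r}$. We conclude by Lemma \ref{lem:A} and an integration in time.

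(b) Let $\phi$ be a standard cut-off function supported in $B_{r/4}(y)$ and equal to $1$ on $B_{r/8}(y)$. Suppose that $g:=b(t-t_1)\phi-w$ has a positive maximum over $[t_1,t_0]\times\R^n$, at a point $(t',x')$. This point lies in $\Omega$, and there
$$
Cb\ge g_t-Lg\ge c\int\frac{g(t',x')-g(t',z)}{(r+|z|)^{n+2s}}\,dz\ge cA(t',r)-Cb .
$$
This fails if $b$ is a small multiple of $A(r)$. For such $b$ we get $w\ge b(t-t_1)$ in $[t_1,t_0]\times B_{r/8}(y)$.
\end{proof}

\begin{lemma}\label{lem:steep}
Suppose that $\inf_{B_r}\tau\le t_0-\e r^{2s}$ for some $\e\in(0,1)$ and all small $r$. Then there are $c,\delta>0$ such that, for all small $r$, $A(r)\ge cr^{-\delta}$ and $v(t_0)\ge cr^{4s}A(r)$ on some ball of radius $r/8$ contained in $B_{2r}\setminus B_{r/8}$.
\end{lemma}
\begin{proof}
Let $x_1$ minimize $\tau$ over $\overline B_r$, and let $q$ be a supergradient of $\tau$ at $x_1$. Take a ball $B_{r/4}(y)\subset\{q\cdot(x-x_1)\le0\}$ with $x_1$ on its boundary. By semiconcavity, $\tau\le t_0-\e r^{2s}+Cr^2\le t_0-\frac\e2r^{2s}$ on this ball, which therefore does not contain the origin. Lemma \ref{lem:twosided}(b) gives the bound on $v$. It also gives
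$$
I(r/8)\ge I(2r)+cA(r)\ge(1+c')I(2r).
$$
Iterating, we obtain $CA(r)\ge I(r)\ge cr^{-\delta}$.
\end{proof}

\section{Classification of singular points}\label{sect:class}

The plan is as follows. In Subsection \ref{sub:approx} we show that $\tau$ is close to a smooth function at every scale where $N\ll r^{2s}$. In Subsection \ref{sub:dich} we identify singular points with critical points of $\tau$, and we prove that at these points the condition $N\ll r^{2s}$ propagates to smaller scales. The two resulting cases are studied in Subsections \ref{sub:finite} and \ref{sub:cusp}.

\subsection{Approximation by polynomials}\label{sub:approx}
Fix a smooth $\zeta_1:\R^n\to[0,1]$ with $\zeta_1=0$ in $B_2$ and $\zeta_1=1$ outside $B_3$, and let $\zeta_r:=\zeta_1(\cdot/r)$. For $x\in B_r$ we separate the short jumps from the long ones:
\begin{equation}\label{eq:split}
m=L\hat v+\Phi,\qquad \hat v:=(1-\zeta_r)v,\qquad \Phi(t,x):=\int\zeta_r(y)v(t,y)K(x-y)\,dy-f(x).
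\end{equation}
For $y\ne0$ and $j\ge1$ we have
\begin{equation}\label{eq:positive}
\Delta^jK(y)=c_j|y|^{-n-2s-2j},\qquad c_j=c_{n,s}\prod_{i=0}^{j-1}(n+2s+2i)(2s+2i+2)\ge c_{n,s}(2j)!.
\end{equation}
The sign in \eqref{eq:positive} allows us to control the derivatives of $\Phi$ without any assumption at larger scales. (A positivity argument of a related kind gives non-degeneracy in the stationary problem \cite{BFR2}.)

\begin{lemma}\label{lem:Phi}
There is $\kappa_0>0$ with the following property. Let $J\ge1$ be an integer, and assume that
$$
\max\{N(0,8r),r^{2J}\}\le\omega,\qquad \kappa:=\omega/r^{2s}\le\kappa_0.
$$
Write $A=A(r)$. Then, for $x\in B_r$, $t,t'\in[t_0-2\omega,t_0+2\omega]$ and $0\le i\le2J$:
\begin{enumerate}
\item[(a)] $\Phi_t\ge cA$, \ $r^i|D_x^i\Phi_t|\le C_JA$, \ and $|\Phi_t(t,x)-\Phi_t(t',x)|\le C\kappa A$;
\item[(b)] $r^i|D^i_x\Phi|\le C_J\,\omega A$;
\item[(c)] $|\Phi(\tau(x),x)|\le C_J\,\kappa^{1/3}\omega A$ if $x\in B_{r/2}$.
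\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:twosided}(a), for the times considered we have $w\le C\omega A$ in $B_{4r}$ and $0\le\hat v\le V:=C\omega^2A$.

(a) We have $\Phi_t=\int\zeta_r(y)w(t,y)K(x-y)\,dy\ge cA(t,r)-C\kappa A$. So all three bounds follow from Lemma \ref{lem:A}, provided $\kappa_0$ is small.

(b) Let $t_\pm:=t_0\pm\omega$. Since $v(t_-)=0$ in $B_{8r}$, we have $\Phi(t_-)=m(t_-)\le0$ in $B_r$. On the other hand $m(t_+)\ge0$ in $B_r$. Let $\phi$ be a standard mollifier supported in $B_r$, with $\phi\ge cr^{-n}$ on $B_{r/2}$. Then
$$
\int\Phi(t_+)\phi\ge-\int\hat v(t_+)L\phi\ge-CVr^{-2s}\ge-C\omega A .
$$
Since $|\Phi(t_+)-\Phi(t_-)|\le C\omega A$ by (a), we obtain
\begin{equation}\label{eq:L1}
r^{-n}\int_{B_{r/2}}|\Phi(t_-)|\le C\omega A .
\end{equation}
Let $M:=\int v(t_-,y)|y|^{-n-2s-2J}dy$. As $v\ge0$, \eqref{eq:positive} gives
$$
\Delta^J\Phi(t_-)\ge C_J^{-1}M-C_J,\qquad |D^{2J}\Phi(t_-)|\le C_J(M+1)\qquad\text{in }B_r .
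$$
We test the first inequality against a mollifier supported in $B_{r/2}$, integrate by parts, and use \eqref{eq:L1}. Since $\omega\ge r^{2J}$ and $A\ge c$, this yields $M+1\le C_Jr^{-2J}\omega A$. So (b) holds for $t=t_-$ and $i=2J$. Interpolation with \eqref{eq:L1} gives all $i\le2J$, and (a) extends the bounds to the other times.

(c) Since $\hat v(\tau(x),\cdot)$ has a minimum at $x$, and $m(\tau(x),x)=0$, we have $\Phi(\tau(x),x)\le0$. For the lower bound, let $\rho:=\kappa^{1/3}r\le r/2$ and let $t$ be slightly larger than $\tau(x)$. The function $\hat v(t,\cdot)-V\chi((\cdot-x)/\rho)$ has a positive maximum at some $x'\in B_\rho(x)$. At that point $m\ge0$ and $L\hat v\le CV\rho^{-2s}$. Hence, by \eqref{eq:split} and (b),
$$
\Phi(t,x)\ge-CV\rho^{-2s}-C_J\frac\rho r\,\omega A\ge-C_J\bigl(\kappa^{1-2s/3}+\kappa^{1/3}\bigr)\omega A .
$$
We conclude by letting $t\downarrow\tau(x)$.
\end{proof}

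\begin{proposition}\label{prop:approx}
There is $\e_1>0$ with the following property. Let $x_0\in G_0$, let $d\ge1$ be an integer, and assume that $\max\{N(x_0,r),r^{d+1}\}\le\omega\le\e_1r^{2s}$. Then for each $j=0,\dots,d$ there is a polynomial $P$ of degree at most $j$, with $P(0)=0$, such that
$$
|\tau(x_0+h)-\tau(x_0)-P(h)|\le C_d\,\omega\Bigl[\Bigl(\frac{|h|}r\Bigr)^{j+1}+\Bigl(\frac\omega{r^{2s}}\Bigr)^{1/3}\Bigr]\qquad\text{for }|h|\le r.
$$
\end{proposition}
\begin{proof}
Let $x_0=0$. We apply Lemma \ref{lem:Phi} with radius $r/8$ and $J=d$, and we set
$$
g(x):=-\frac{\Phi(t_0,x)}{\Phi_t(t_0,x)} .
$$
By (a) and (b), $r^i|D^ig|\le C_d\,\omega$ in $B_{r/8}$ for $i\le d+1$. By (a),
$$
\Phi(\tau(x),x)=\Phi(t_0,x)+(\tau(x)-t_0)\Phi_t(t_0,x)+O(\kappa\omega A),
$$
so (c) gives $|\tau-t_0-g|\le C_d\,\kappa^{1/3}\omega$ in $B_{r/16}$. In particular $|g(0)|\le C_d\,\kappa^{1/3}\omega$. We take for $P$ the Taylor polynomial of $g-g(0)$ of order $j$. For $|h|\ge r/16$ the estimate is trivial, because $|P|\le C_d\,\omega$ in $B_r$.
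\end{proof}

We record one consequence. Suppose that $N(x_0,r)\le Mr^\mu$ for all small $r$, with $M\ge1$ and $2s<\mu<d+1$. Set $\gamma:=(\mu-2s)/3$, and use the proposition with $\omega=Mr^\mu$ on the ball of radius $\rho=r^{1+\gamma/(d+1)}$. For all small $\rho$ we get
\begin{equation}\label{eq:gain}
\inf_{\deg P\le d}\|\tau-P\|_{L^\infty(B_\rho(x_0))}\le C\rho^{\mu'},\qquad \mu':=\frac{(d+1)(\mu+\gamma)}{d+1+\gamma}\in(\mu,d+1).
\end{equation}
We will combine this with Campanato's classical argument. Comparing the best polynomials at consecutive dyadic scales, a bound $C\rho^\nu$ as in \eqref{eq:gain}, with $\nu\notin\mathbb N$, gives a single polynomial $T$ of degree less than $\nu$ with $|\tau(x)-T(x)|\le C|x-x_0|^\nu$.

\subsection{A dichotomy at singular points}\label{sub:dich}

\begin{proposition}\label{prop:C1}
We have $\tau\in C^1(G)$ and $S=\{x\in G:\nabla\tau(x)=0\}$.
\end{proposition}
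\begin{proof}
For $s<1/2$, \eqref{eq:gain} holds with $\mu=d=1$, uniformly on $G_0$. Hence $\tau\in C^{1,\alpha}_{\rm loc}(G)$, as in \cite{RT}, and the claim follows from the implicit function theorem.

Let $s\ge1/2$. Near a regular point the Lipschitz graph of $\tau$ is a $C^1$ hypersurface whose normal has a non-zero spatial component. So $\tau$ is $C^1$ there and $\nabla\tau\ne0$. We claim that at a singular point, say the origin, the only supergradient of $\tau$ is zero. This suffices, since an everywhere differentiable semiconcave function is $C^1$.

Suppose that $\tau(x)\le t_0+q\cdot x+C_1|x|^2$ near the origin, with $q\neq0$. If $s=1/2$, Lemma \ref{lem:steep} gives $\sup_{B_{2r}}v(t_0)\ge cr^{2-\delta}$, against (A3). If $s>1/2$, fix $\beta\in(s,1)$ and let
$$
z(t,x):=\bigl(t-t_0-q\cdot x-C_1|x|^2\bigr)_+^\beta .
$$
We may take $C_1$ large. Then, for $t$ close to $t_0$, the set $\{z(t)>0\}$ is a ball of radius close to $|q|/(2C_1)$ contained in $\{v(t)>0\}$. Let $d$ be the distance to its boundary. Inside the ball, \eqref{eq:power} gives
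$$
z_t-Lz\le Cd^{\beta-1}-cd^{\beta-2s}+C\le C',
$$
because $2s>1$. By Lemma \ref{lem:comp}, $w\ge cz$ near $(t_0,0)$. Integrating in time, $\sup_{B_r}v(t_0)\ge cr^{1+\beta}$, again against (A3).
\end{proof}

We fix an exponent $\mu_0$ with $\max\{2s,3/2\}<\mu_0<2$.

\begin{lemma}\label{lem:eps}
There is $\e_0>0$ such that the following holds, after decreasing $r_0$ if needed. If $x\in G_0$ and $N(x,r)\le\e_0r^{2s}$ for some $r\le r_0$, then
$$
N(x,\rho)\le Cr^{2s}(\rho/r)^{\mu_0}\qquad\text{whenever }|\nabla\tau(x)|\le\rho\le r.
$$
\end{lemma}
\begin{proof}
Let $\vartheta\in(0,1)$ be small, and take $\e_0\le\min\{\e_1,\vartheta^6\}$ and $r_0^{2-2s}\le\e_0$. Set $\rho_i:=\vartheta^ir$ and $\omega_i:=\e_0r^{2s}\vartheta^{i\mu_0}$, so that $\rho_i^2\le\omega_i\le\e_0\rho_i^{2s}$. We show by induction that $N(x,\rho_i)\le\omega_i$ as long as $\rho_i\ge|\nabla\tau(x)|$.

Assume this for $i$, and let $\rho_{i+1}\ge|\nabla\tau(x)|$. Proposition \ref{prop:approx} with $d=1$ gives $b\in\R^n$ such that
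$$
|\tau(x+h)-\tau(x)-b\cdot h|\le C\vartheta^2\omega_i\qquad\text{for }|h|\le\rho_{i+1}.
$$
By semiconcavity, $\tau(x+h)-\tau(x)\le C\rho_{i+1}^2\le C\vartheta^2\omega_i$ on the same ball. Hence $|b|\rho_{i+1}\le C\vartheta^2\omega_i$. It follows that $N(x,\rho_{i+1})\le C\vartheta^2\omega_i\le\omega_{i+1}$ if $\vartheta$ is small.
\end{proof}

Thus at every $x_0\in S$ exactly one of the following holds:
\begin{align}
N(x_0,r)&=O(r^{\mu_0})\quad\text{as }r\to0,\label{eq:alt1}\\
N(x_0,r)&>\e_0r^{2s}\quad\text{for all }r\le r_0.\label{eq:alt2}
\end{align}

\subsection{Points of finite order and flat points}\label{sub:finite}
In this subsection the origin is a singular point satisfying \eqref{eq:alt1}. By Lemma \ref{lem:twosided}(a), $w(t_0)\le Cr^{\mu_0}A(r)$ in $B_r$. Hence $A(r)\le I(r)+Cr^{\mu_0-2s}A(r)$, so $A(r)\le2I(r)$ for small $r$. This in turn gives $I(r/2)\le(1+Cr^{\mu_0-2s})I(r)$. Therefore
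\begin{equation}\label{eq:Abounded}
\sup_{r\le r_0}A(r)<\infty,\qquad a:=\int w(t_0,y)K(y)\,dy\in(0,\infty).
\end{equation}
Using Lemma \ref{lem:twosided}(a) again, we find that for small $r$
\begin{equation}\label{eq:vN}
\sup_{B_r}v(t_0)\le CN(0,8r)^2 .
\end{equation}

\begin{proposition}\label{prop:finite}
If the origin is not flat, then $\tau(x)=t_0+P(x)+O(|x|^{k+\alpha})$, where $\alpha>0$ and $P\not\equiv0$ is a homogeneous polynomial of degree $k\ge2$. Moreover \eqref{eq:blowup} holds, with $a$ as in \eqref{eq:Abounded}.
\end{proposition}
\begin{proof}
\textit{$\bullet$ Expansion of $\tau$.} Let $\mu^*\in[\mu_0,\infty)$ be the supremum of the exponents $\mu$ such that $N(0,r)=O(r^\mu)$. Fix an integer $d\ge\mu^*$. If $\mu<\mu^*$ is close to $\mu^*$, the exponent $\mu'$ in \eqref{eq:gain} exceeds $\mu^*$. Choose $\nu\in(\mu^*,\mu')$ so that $(\mu^*,\nu]$ contains no integer. Then $\tau=t_0+P+O(|x|^\nu)$, with $\deg P<\nu$. By the definition of $\mu^*$, $P\not\equiv0$ and $P$ has no term of degree less than $\mu^*$. So $\mu^*$ is an integer $k\ge2$, and $P$ is homogeneous of degree $k$.

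\textit{$\bullet$ Blow-up of $v$.} Fix $R\ge1$ and $0<\delta<\min\{1,a\}$. Let $\omega=C_Rr^k$, with $C_R$ so large that $\omega\ge\max\{N(0,16Rr),Rr^k\}$ for small $r$. We use \eqref{eq:split} and Lemma \ref{lem:Phi} with radius $2Rr$ and $J=k$. For $|t-t_0|\le\omega$, the function $\hat w:=(1-\zeta_{2Rr})w$ satisfies
$$
0\le\hat w\le C\omega,\qquad \hat w_t-L\hat w=\Phi_t\quad\text{in }\Omega\cap\{|x|<2Rr\}.
$$
By Lemma \ref{lem:Phi}(a), \eqref{eq:Abounded} and dominated convergence, $\Phi_t\to a$ uniformly on $\{|t-t_0|\le\omega,\ |x|<2Rr\}$ as $r\to0$.

Given $\bar x\in B_{Rr}$, let $\tau^-$ and $\tau^+$ be the minimum and maximum of $\tau$ on $\overline B_{\delta r}(\bar x)$. Set $b(x):=C_1\omega\chi((x-\bar x)/(\delta r))$, with $C_1$ large and independent of $r$. Since $k>2s$, $Lb\to0$ uniformly. For small $r$ the maximum principle then applies to
$$
\hat w-(a+\delta)(t-\tau^-)-b\quad\text{for }t\ge\tau^-,\qquad (a-\delta)(t-\tau^+)-\hat w-b\quad\text{for }t\ge\tau^+ .
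$$
Indeed, for $t\le t_0+\omega$ these functions can be positive only in $\Omega\cap\{|x-\bar x|<\delta r\}$, and there they are subsolutions. We obtain
$$
(a-\delta)(t-\tau^+)_+\le w(t,\bar x)\le(a+\delta)(t-\tau^-)_+\qquad\text{for }|t-t_0|\le\omega.
$$
Moreover $r^{-k}(\tau^\pm-t_0)=P(\bar x/r)+O(\delta)+o(1)$. We integrate in time starting from $t_0-\omega$, and let $r\to0$ and then $\delta\to0$. This gives \eqref{eq:blowup}.
\end{proof}

The next argument is a strong unique continuation principle. Like Lemma \ref{lem:Phi}(b), it comes from the sign in \eqref{eq:positive}.

\begin{proof}[Proof of Theorem \ref{thm:flat}(a)]
The function $f$ is analytic in $\{f>0\}$ (see the appendix), and this open set contains the closed set $\Lambda_{t_0}$. Suppose that the origin is flat. By \eqref{eq:vN}, $v(t_0)$ vanishes there to infinite order. For any $J$, Lemma \ref{lem:Phi}(b) with $\omega=r^{2J}$ gives $D^i_x\Phi(t_0,0)\to0$ as $r\to0$, for all $i<2J$. Thus, for every multi-index $\beta$,
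\begin{equation}\label{eq:moments}
\int v(t_0,y)\,(\p^\beta K)(-y)\,dy=\p^\beta f(0).
\end{equation}
Choose $R>0$ such that $B_R\subset\{f>0\}$ and $|\Delta^jf(0)|\le C(2j)!\,R^{-2j}$ for all $j$. By \eqref{eq:positive} and \eqref{eq:moments},
$$
\int v(t_0,y)\,|y|^{-n-2s}\Bigl(\frac R{|y|}\Bigr)^{2j}dy\le C\qquad\text{for all }j .
$$
Letting $j\to\infty$, we get $v(t_0)\equiv0$ in $B_R$. Hence $m(t_0,x)=\int v(t_0,y)K(x-y)\,dy-f(x)$ is analytic in $B_R$, and by \eqref{eq:moments} it vanishes identically there. By \eqref{eq:mzero}, $\tau\equiv t_0$ in $B_R$. In particular all points of $B_R$ are flat.

The radius $R$ can be chosen uniformly on bounded subsets of $\Lambda_{t_0}$. So the set of flat points in $\{\tau=t_0\}$ is both open and closed in $\R^n$. This gives $\tau\equiv t_0$, which is impossible since $\tau=0$ on $B^*$.
\end{proof}

\subsection{Cusp points}\label{sub:cusp}
Now let the origin be a singular point satisfying \eqref{eq:alt2}. Since $\tau\le t_0+C|x|^2$, we have $\inf_{B_r}\tau\le t_0-\e_0r^{2s}$ for small $r$, so Lemma \ref{lem:steep} applies. This cannot happen for $s\le1/2$, because $N(0,r)=o(r)$ by Proposition \ref{prop:C1}.

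\begin{proposition}\label{prop:cusp}
There is a unit vector $e$ with the following property. For every $\e>0$ there is a ball around the origin in which $\p_{\xi\xi}\tau\le-1$, in the sense of distributions, for all unit vectors $\xi$ with $|\xi\cdot e|\ge\e$.
\end{proposition}
\begin{proof}
Let $W:=r^{2s}A(r)$. By Lemma \ref{lem:A}, $w\le CW$ in $\{|t-t_0|\le r^{2s}\}\times B_{8r}$. We first show that in some directions the second derivatives of $v$ are, on average, much larger than $W$. We then turn this into a pointwise bound.

\textit{Step 1: convexity on average.} Let $\phi\in C_c^\infty(B_{4r})$ be a radial non-increasing mollifier at scale $r$, with $|\nabla\phi|\ge cr^{-n-1}$ on $B_{2r}\setminus B_{r/8}$. Set $\bar v(t):=v(t)*\phi$ and $H(t):=D_x^2\bar v(t,0)$.

By \eqref{eq:key}, $V:=v(t_0)+CW|x|^2$ is convex in $B_{8r}$. Also $V\ge0=V(0)$, so $x\cdot\nabla V\ge V$. By Lemma \ref{lem:steep},
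$$
\int V\Delta\phi=\int|\nabla\phi|\,\frac{x\cdot\nabla V}{|x|}\ge\int|\nabla\phi|\,\frac V{|x|}\ge cr^{2s-2}W.
$$
Hence $H(t_0)\ge-CW\,{\rm Id}$, and for small $r$ its largest eigenvalue is at least $cr^{2s-2}W$. Let $e_r$ be a corresponding unit eigenvector. From now on $r$ tends to zero along a sequence for which $e_r$ converges, and we call the limit $e$.

Since $|H(t)-H(t_0)|\le C|t-t_0|r^{-2}W$, there is $\delta=\delta(\e)\in(0,1/4)$ such that, for small $r$,
$$
H(t)[\xi,\xi]\ge2\lambda W,\qquad\lambda:=c\,\e^2r^{2s-2},\qquad\text{if }|t-t_0|\le2\delta r^{2s}\text{ and }|\xi\cdot e|\ge\e .
$$
For such $\xi$, and for $\Xi=(\ell,\xi)$ with $|\ell|\le1$, define
$$
z(X):=h^{-2}\bigl(v(X+h\Xi)+v(X-h\Xi)-2v(X)\bigr).
$$
The function $\bar v$ is semiconvex in $t$, and its derivatives in $x$ are bounded and Lipschitz in $t$. So a Taylor expansion in $x$ gives $\int z(t)\phi\ge H(t)[\xi,\xi]-C_r(|\ell|+h)$. Hence there is $\ell_r>0$ such that
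\begin{equation}\label{eq:avg}
\int z(t)\phi\ge\lambda W\qquad\text{if }|t-t_0|\le2\delta r^{2s},\quad|\ell|\le\ell_r,\quad 0<h\le\ell_r.
\end{equation}

\textit{Step 2: a pointwise bound.} We claim that, if $r$ is small, then $z\ge w$ in $Q:=\{|t-t_0|\le\delta r^{2s}\}\times B_r$. By (A2), \eqref{eq:key} and \eqref{eq:pointwise}, for $t$ near $t_0$ we have
$$
z\ge-C\ \text{ in }\R^n,\qquad z\ge-Cw\ \text{ in }B_1,\qquad z_t-Lz\ge-C\ \text{ in }\Omega.
$$
In particular $w-z\le Cw\le C_1W$ in $\{|t-t_0|\le r^{2s}\}\times B_{8r}$. Fix $(\bar t,\bar x)\in Q$ and set
$$
g:=w-z-C_1W\Bigl[\chi\Bigl(\frac{x-\bar x}r\Bigr)+\frac{\bar t-t}{\delta r^{2s}}\Bigr].
$$
Suppose that $g(\bar t,\bar x)>0$. Then $g$ has a positive maximum over $[\bar t-\delta r^{2s},\bar t\,]\times\overline B_{8r}$, at a point $(t',x')\in\Omega$ with $t'>\bar t-\delta r^{2s}$ and $x'\in B_{2r}$. At that point
$$
g_t-Lg\le C+C_\delta r^{-2s}W\le C_\delta A(r).
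$$
On the other hand, $K(x'-y)\ge cr^{-2s}\phi(y)$, and $g(t',x')-g(t',y)\ge(z-w)_+(t',y)$ in $B_{8r}$. So \eqref{eq:avg} gives
$$
g_t-Lg\ge cr^{-2s}\int(z-w)(t')\phi-\int_{|y|>8r}(w-z)_+(t',y)K(x'-y)\,dy\ge(c\lambda-C)A(r).
$$
Since $\lambda\to\infty$ as $r\to0$, this is a contradiction, and the claim follows.

\textit{Step 3: conclusion.} Fix such an $r$ and let $h\to0$. Then $D^2_{t,x}v[\Xi,\Xi]\ge w$ in $Q\cap\Omega$ whenever $|\ell|\le\ell_r$. The functions $\tau_\eta$ in \eqref{eq:level} are uniformly semiconcave and converge to $\tau\in C^1$, so their gradients converge locally uniformly. Hence, on a small ball around the origin and for all small $\eta$, we have $|\nabla\tau_\eta|\le\ell_r$ and $(\tau_\eta(x),x)\in Q$. By \eqref{eq:level}, $\p_{\xi\xi}\tau_\eta\le-1$ there, and we let $\eta\to0$.
\end{proof}

In the ball given by the proposition, $\tau$ is strictly concave along every segment whose direction satisfies $|\xi\cdot e|\ge\e$. Such a segment contains at most one singular point. If it passes through the origin, then $\tau<t_0$ at all its other points. As $\e$ is arbitrary, this proves statement (ii) of Theorem \ref{thm:class}. All that remains of that theorem is the description of the nearby singular points in (i).

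\section{Size of the singular set and of the free boundary}\label{sect:size}

In this section $E$ denotes either $S$ or one of the sets $\Gamma_t=\{\tau=t\}$. All constants are independent of $t$. We prove that, near any point of $G$ which is not flat, $E$ can be covered by $C\rho^{1-n}$ balls of radius $\rho$.

\subsection{Regular points and cusp points}

\begin{lemma}\label{lem:cone}
Let $F$ be contained in a ball of radius $R$. Assume that for every $x\in F$ there is a unit vector $\nu_x$ such that $x+\lambda\xi\notin F$ whenever $0<\lambda\le cR$, $|\xi|=1$ and $|\xi-\nu_x|\le1/4$. Then, for $\rho\le R$, the set $F$ can be covered by $C(R/\rho)^{n-1}$ balls of radius $\rho$, with $C=C(n,c)$.
\end{lemma}
\begin{proof}
Split $F$ into a bounded number of pieces of diameter at most $cR$, on each of which $\nu_x$ stays within $1/8$ of a fixed unit vector $\nu$. Each piece lies on a Lipschitz graph over $\nu^\perp$, with a universal constant.
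\end{proof}

Suppose that $|\nabla\tau(x)|\ge R$, and take $\nu_x=-\nabla\tau(x)/|\nabla\tau(x)|$. For $\lambda$ and $\xi$ as in the lemma, with $c$ small, semiconcavity gives $\tau(x+\lambda\xi)\le\tau(x)-\lambda R/2+C\lambda^2<\tau(x)$. So, for any ball $B\subset G_0$ of radius $R$ and any $\rho\le R$,
\begin{equation}\label{eq:regcover}
\{x\in E\cap B:|\nabla\tau(x)|\ge R\}\quad\text{is covered by }C(R/\rho)^{n-1}\text{ balls of radius }\rho .
\end{equation}
(The set is empty if $E=S$.) This settles a neighborhood of each regular point.

Near a cusp point we use Proposition \ref{prop:cusp} with $\e=1/4$. If $\nabla\tau(x)=0$ we take $\nu_x=e$. Otherwise we choose the sign of $e$ so that $e\cdot\nabla\tau(x)\le0$, and we let $\nu_x$ bisect the angle between $e$ and $-\nabla\tau(x)$. Then $|\xi-\nu_x|\le1/4$ implies $|\xi\cdot e|\ge1/4$ and $\xi\cdot\nabla\tau(x)\le0$. So both $\tau$ and $\p_\xi\tau$ decrease strictly along $x+\lambda\xi$, $\lambda\ge0$, and Lemma \ref{lem:cone} applies to $E$.

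\subsection{Points of finite order}
Let $x_*$ be a point of order $k$, and let $G_0$ be a closed ball around it. We argue by induction on an approximate order of vanishing. This scheme goes back to the work of Naber and Valtorta on critical sets of elliptic equations \cite{NV}. Here Proposition \ref{prop:approx} takes the place of the frequency function.

Write $\sigma(x):=|\nabla\tau(x)|$. By continuity of $N$ and Lemma \ref{lem:eps}, there is $r_2>0$ such that, for all $x$ near $x_*$,
\begin{equation}\label{eq:upper}
N(x,r)\le Cr^{\mu_0}\le\e_1r^{2s}\qquad\text{if }\sigma(x)\le r\le r_2 .
\end{equation}
Let $\gamma:=(\mu_0-2s)/3$, and let $\theta>0$ be a small constant to be fixed. For $0\le j\le k$ we denote by $\OO_j(x,r)$ the condition
$$
N(x,\theta r)\ge\theta^{j+1/2}N(x,r),
$$
which says that $x$ has order at most $j$ at scale $r$. By Proposition \ref{prop:finite} we can choose a small $r_1\le r_2$, with $r_1^\gamma\le\theta^{2k+2}$, such that
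\begin{equation}\label{eq:start}
N(x,\theta r_1)>\max\bigl\{\theta^{k+1/2}N(x,r_1),\,r_1^{k+1}\bigr\},\qquad\sigma(x)<r_1
\end{equation}
for $x=x_*$. Then \eqref{eq:upper} and \eqref{eq:start} hold for all $x$ in a small ball $U$ centered at $x_*$. We call $r>0$ \textit{admissible} for $x$ if $\sigma(x)\le r\le r_1$.

\begin{lemma}\label{lem:order}
If $\theta$ is small, the following holds for $x\in U$, $r$ admissible, and $0\le j\le k$.
\begin{enumerate}
\item[(a)] There is a polynomial $P$ of degree at most $j$, with $P(0)=0$, such that
$$
|\tau(x+h)-\tau(x)-P(h)|\le CN(x,r)\bigl[(|h|/r)^{j+1}+r^\gamma\bigr]\qquad\text{for }|h|\le r,
$$
where $C$ does not depend on $\theta$.
\item[(b)] $\OO_j(x,r)$ implies $\OO_j(x,\theta r)$.
\item[(c)] $\OO_0(x,r)$ is false. If $x\in S$, then $\OO_1(x,r)$ is false too.
\end{enumerate}
\end{lemma}
\begin{proof}
We write $N(r)=N(x,r)$. Suppose first that $N(r)\ge r^{k+1}$. Then (a) follows from \eqref{eq:upper} and Proposition \ref{prop:approx} with $\omega=N(r)$. If $\OO_j(x,r)$ holds, then
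$$
\|P\|_{L^\infty(B_{\theta r})}\ge N(\theta r)-C\theta^{j+1}N(r)\ge\tfrac12N(\theta r).
$$
Since $\deg P\le j$, it follows that
$$
N(\theta^2r)\ge c\theta^jN(\theta r)-C\theta^{2j+2}N(r)\ge\bigl(c\theta^j-C\theta^{j+3/2}\bigr)N(\theta r)\ge\theta^{j+1/2}N(\theta r).
$$
This is (b). Now we start from \eqref{eq:start} and apply this repeatedly with $j=k$. As long as $\theta^ir_1$ is admissible, we find that $\OO_k(x,\theta^ir_1)$ holds and that
\begin{equation}\label{eq:lower}
N(\theta^{i+1}r_1)\ge\theta^{i(k+1/2)}r_1^{k+1}\ge(\theta^ir_1)^{k+1}.
\end{equation}
So $N(r)\ge r^{k+1}$ for every admissible $r$, and (a) and (b) are proved.

By (a) with $j=0$ we have $N(\theta r)\le C\theta N(r)$, so $\OO_0$ is false. If $x\in S$, all radii up to $r_1$ are admissible. Then $\OO_1(x,r)$ would give $N(\theta^ir)\ge\theta^{3i/2}N(r)$ for all $i$. This contradicts \eqref{eq:upper}, as $\mu_0>3/2$.
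\end{proof}

For $x\in U$, let $R_j(x)$ be the largest admissible $r$ for which $\OO_j(x,r)$ holds. If there is none, set $R_j(x):=\sigma(x)$. Thus $R_k=r_1$ and $R_0=\sigma$. The case $j=k$ of the next proposition is the desired bound near $x_*$.

\begin{proposition}\label{prop:cover}
Let $\theta$ be small. Let $0\le j\le k$, let $B$ be a ball of radius $R\le r_1$, and let $0<\rho\le R$. Then $\{x\in E\cap U\cap B:R_j(x)\ge R\}$ can be covered by $C(R/\rho)^{n-1}$ balls of radius $\rho$.
\end{proposition}
\begin{proof}
For $j=0$ this is \eqref{eq:regcover}. Let $j\ge1$ and assume the result for $j-1$. Let $\eta>0$ be small depending on $\theta$, and set $R':=100\eta R$. We cover $B$ by balls $B'$ of radius $\eta R$. By the inductive hypothesis, it suffices to assume $\rho\le\eta R$ and to cover
$$
F:=\{x\in E\cap U\cap B':\ R_j(x)\ge R,\ R_{j-1}(x)<\eta R\}.
$$
We may assume $F\ne\emptyset$. For a polynomial $Q$ we write $\|Q\|:=\sup_{B_1}|Q|$.

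\textit{Step 1: approximation with a summable error.} Let $x\in F$. We iterate Lemma \ref{lem:order}(b) starting from $R_j(x)$. This gives $N(x,r')\le C_\theta(r'/r)^{j+1/2}N(x,r)$ for admissible radii $r\le r'\le R$. Define $\beta\in(0,1)$ by $\gamma(1-\beta)=\beta(k+1)$, and apply Lemma \ref{lem:order}(a) at the radius $r'=r(R/r)^\beta$. Both $(r/r')^{j+1}$ and $(r')^\gamma$ are at most $(r/R)^{\beta(j+1)}$. So there is a polynomial $P_{x,r}$ of degree at most $j$, vanishing at the origin, such that
\begin{equation}\label{eq:step1}
\|\tau(x+\cdot)-\tau(x)-P_{x,r}\|_{L^\infty(B_r)}\le\e(r)N(x,r),\qquad\e(r):=C_\theta(r/R)^{\beta/2}.
\end{equation}
We fix $\eta$ so that $\sum_{i\ge0}\e(2^{-i}R')\le\theta^k$.

\textit{Step 2: one polynomial serves all points and scales.} In this step the constants depend only on $n$ and $k$. Let $R_{j-1}(x)<r\le R'$. Since $\OO_{j-1}(x,r)$ is false, $|P_{x,r}|\le2\theta^{j-1/2}N(x,r)$ in $B_{\theta r}$. Hence the terms of $P_{x,r}$ of degree less than $j$ are bounded by $C\theta^{1/2}N(x,r)$ in $B_r$. If $Q_{x,r}$ denotes the part of degree $j$, it follows that $N(x,r)$ and $r^j\|Q_{x,r}\|$ differ by at most a factor $2$.

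The part of degree $j$ is unchanged by translations. So, comparing the approximations \eqref{eq:step1} on overlapping balls,
$$
\|Q_{x,r}-Q_{x,r'}\|\le C\e(r)\|Q_{x,r}\|,\qquad \|Q_{x,R'}-Q_{x',R'}\|\le C\e(R')\|Q_{x,R'}\|,
$$
for admissible $r'\in[r/2,r]$ and for $x'\in F$. We sum these errors over dyadic scales. We find a single homogeneous polynomial $Q\not\equiv0$ of degree $j$ such that
\begin{equation}\label{eq:Q}
\|\tau(x+\cdot)-\tau(x)-Q\|_{L^\infty(B_r)}+\|P_{x,r}-Q\|_{L^\infty(B_r)}\le C\theta^{1/2}r^j\|Q\|
\end{equation}
for all $x\in F$ and $R_{j-1}(x)<r\le R'$.

\textit{Step 3: reduction to a packing estimate.} For $x,y\in F$ set
$$
r_x:=\max\{R_{j-1}(x),\rho\},\qquad\varrho(y):=\inf_{x\in F}\bigl(|y-x|+r_x\bigr).
$$
Then $\varrho$ is $1$-Lipschitz and $\rho\le\varrho(y)\le r_y\le\eta R$. By Vitali's lemma there are points $y_i\in F$, with $\varrho_i:=\varrho(y_i)$, such that the balls $B_{\varrho_i/10}(y_i)$ are disjoint and the balls $B_{\varrho_i/2}(y_i)$ cover $F$.

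Every $y\in F\cap B_{\varrho_i/2}(y_i)$ has $r_y\ge\varrho_i/2$. So either $\varrho_i\le2\rho$, or $R_{j-1}\ge\varrho_i/2$ on this set and the inductive hypothesis applies. In both cases the set is covered by $C(\varrho_i/\rho)^{n-1}$ balls of radius $\rho$. It remains to prove that
\begin{equation}\label{eq:packing}
\sum_i\varrho_i^{n-1}\le CR^{n-1}.
\end{equation}
Choose $x_i\in F$ with $|y_i-x_i|+r_{x_i}<2\varrho_i$. Let $\delta_0=\delta_0(n,k)$ be small; it is fixed before $\theta$. We distinguish two cases.

\textit{$\bullet$ Case 1: $\|Q-\lambda(x\cdot e)^j\|<\delta_0\|Q\|$ for some $\lambda\in\R$ and some unit vector $e$.} We claim that
\begin{equation}\label{eq:slab}
|(y-x)\cdot e|\le10^{-3}r\qquad\text{if }x,y\in F,\quad r_x<r\le R',\quad|y-x|\le r/2 .
\end{equation}
If $E=\Gamma_t$ then $\tau(y)=\tau(x)$, and \eqref{eq:Q} gives $|(y-x)\cdot e|^j\le C(\delta_0+\theta^{1/2})r^j$.

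If $E=S$ then $j\ge2$ by Lemma \ref{lem:order}(c), which also gives $N(y,\theta r/2)\le2\theta^{3/2}N(x,r)$. By \eqref{eq:step1}, the oscillation of $P_{x,r}$ on $B_{\theta r/2}(y-x)$ is then at most $C\theta^{3/2}N(x,r)$. Hence $r|\nabla P_{x,r}(y-x)|\le C\theta^{1/2}N(x,r)$, and \eqref{eq:Q} gives $|(y-x)\cdot e|^{j-1}\le C(\delta_0+\theta^{1/2})r^{j-1}$. In both situations $C=C(n,k)$, and \eqref{eq:slab} follows.

Now let $i\ne l$ and $d:=|y_i-y_l|$, so that $d\ge(\varrho_i+\varrho_l)/10$. We apply \eqref{eq:slab} with $x=x_i$ and $r=50d$ to both $y_i$ and $y_l$. This gives $|(y_i-y_l)\cdot e|\le d/10$. So the projections onto $e^\perp$ of the balls $B_{\varrho_i/20}(y_i)$ are disjoint, and \eqref{eq:packing} follows.

\textit{$\bullet$ Case 2: there are no such $\lambda$ and $e$.} Then $n\ge2$ and $j\ge2$. The polynomials with this property and with $\|Q\|=1$ form a compact set, on which the linear map $\xi\mapsto\p_\xi Q$ has rank at least two. So there is an orthogonal projection $\Pi$ of rank two such that
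$$
\|\p_\xi Q\|\ge c(\delta_0)|\Pi\xi|\,\|Q\|\qquad\text{for all }\xi\in\R^n.
$$
Let $x,x'\in F$ with $d:=|x-x'|\ge\max\{r_x,r_{x'}\}$. We use \eqref{eq:Q} at both points with radius $2d$. It shows that $Q(x'-x+\cdot)-Q$ differs from a constant by at most $C\theta^{1/2}d^j\|Q\|$ in $B_d$. The part of degree $j-1$ of this polynomial is $\p_{x'-x}Q$. Hence $\|\p_{x'-x}Q\|\le C\theta^{1/2}d\,\|Q\|$, and $|\Pi(x'-x)|\le d/2$ if $\theta$ is small.

Projecting onto $\ker\Pi$, we see that for $r\le R$ an $r$-separated subset of $\{x\in F:r_x\le r\}$ has at most $C(R/r)^{n-2}$ points. The points $y_i$ with $\varrho_i\in(r/4,r/2]$ lie within distance $r$ of $\{x\in F:r_x\le r\}$, and they are $(r/20)$-separated. So there are at most $C(R/r)^{n-2}$ of them, and they contribute at most $CrR^{n-2}$ to the sum in \eqref{eq:packing}. Summing over dyadic $r\le R$ concludes the proof.
\end{proof}

\subsection{Proof of the main results}

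\begin{proof}[End of the proof of Theorem \ref{thm:class}]
Let $x_*$ have order $k$ and polynomial $P$. By \eqref{eq:upper} and \eqref{eq:lower}, every point of $S\cap U$ has finite order at most $k$. Let $Z$ be the set of points of order $k$ in $U\cap B_{\eta r_1}(x_*)$. By Lemma \ref{lem:order}(b), $R_{k-1}=0$ on $Z$. So Steps 1 and 2 above apply to these points, with $E=S$, $j=k$ and $R=r_1$. By \eqref{eq:Q} we have $N(x,r)\le Cr^k$. Then \eqref{eq:step1} and Campanato's argument give, uniformly for $x\in Z$,
$$
|\tau(x+h)-\tau(x)-P_x(h)|\le C|h|^{k+\beta/2},
$$
where $P_x$ is the homogeneous polynomial of Proposition \ref{prop:finite} at $x$.

We conclude as in \cite{Caf,GP}. These uniform expansions imply Whitney's compatibility conditions. So there is $T\in C^{k,\beta/2}(\R^n)$ with Taylor polynomial $\tau(x)+P_x$ at each $x\in Z$. The map $D^{k-1}T$ vanishes on $Z$, and its differential at $x_*$ has kernel $\{\xi:\p_\xi P\equiv0\}$. We select a maximal family of its components with independent gradients at $x_*$, and apply the implicit function theorem.
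\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:flat}(b) and \ref{thm:size}]
There are no flat points near a regular point or near a point of finite order. There are none near a cusp point either, since there Proposition \ref{prop:cusp} gives $N(x,r)\ge r^2/2$ for $x\in S$ and small $r$. So $\Sigma_\infty$ is closed in $\Gamma$.

For every $k$, the flat points in $G$ form a countable union of sets on which $|\tau(x)-\tau(y)|\le|x-y|^k$. Hence their image under $\tau$ has Hausdorff dimension at most $n/k$, for every $k$.

By Theorem \ref{thm:class}, the non-flat points of $S$ are covered by countably many Lipschitz hypersurfaces. Moreover $\Gamma_t\setminus S$ is a $C^1$ hypersurface, and $x\mapsto(\tau(x),x)$ is locally Lipschitz on $G$. This proves the rectifiability statements.

Finally, let $\CC\cap\Sigma_\infty=\emptyset$. The projection of $\Gamma\cap\CC$ is a compact subset of $G$ without flat points. We have shown that each of its points has a neighborhood in which $S$ and all the sets $\Gamma_t$ are covered by $C\rho^{1-n}$ balls of radius $\rho$. By compactness this gives estimate (b) of Theorem \ref{thm:size}. Estimate (a) follows as well, because semiconcavity gives $|\tau(x)-\tau(y)|\le C|x-y|^2$ for nearby $x,y\in S$. Together with Theorem \ref{thm:flat}(a), this proves Theorem \ref{thm:size}.
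\end{proof}

\section{Sharpness of the results}\label{sect:examples}

For $g\in C_c^\infty(\R^n)$ with $\int g=0$, we define $(-\Delta)^{-s}g$ by the Fourier multiplier $|\xi|^{-2s}$. Since $|\xi|^{-2s}\hat g$ is integrable and decays rapidly, this function is smooth, has bounded derivatives of all orders, and tends to zero at infinity.

We also use the limit $u_\infty:=\lim_{t\to\infty}u(t)$. It is bounded and Lipschitz, and it satisfies $u_\infty\ge e^{hL}u_\infty$ for all $h>0$. Hence it is constant if it is periodic. It is also constant if $n=1$ and $s\ge1/2$, because the stable process is then recurrent. In both cases $\tau<\infty$ on $\{\psi<\sup\psi\}$.

\subsection{The dimension $n-1$ is attained}
Let $\psi(x)=\cos x_1+\cos2x_1$. On the hyperplane $\{x_1=\pi\}$ we have $\psi=0$, so $\tau<\infty$ there. We also have $f=4^s-1>0$ there, and this implies $\tau>0$. Indeed, if $f\ge c>0$ in $B_\delta(\bar x)$, the maximum principle gives $v\le\|w\|_{L^\infty}\,t\,\chi((x-\bar x)/\delta)$ for small $t$. By symmetry $\nabla\tau=0$ on the hyperplane, so the whole hyperplane is singular.

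\subsection{Analyticity cannot be dropped}
For smooth obstacles the stationary problem is known to have very large sets of non-regular points \cite{FR}. The same happens here.

\begin{proposition}
Let $s\in(0,1)$, let $Z\subset B_1$ be compact, and let $t_0>0$. There is an obstacle satisfying \eqref{eq:psi} for which $\Gamma_{t_0}\cap B_1=Z$ and $Z\subset S$.
\end{proposition}
\begin{proof}
Start from $\psi\in C_c^\infty(\R^n)$ with $0\le\psi\le1$ and $\psi=1$ on $B_1$. Then $\tau=\infty$ in $B_1$, and $m(t_0)$ is smooth and negative there. Let $q\ge0$ be a smooth function vanishing exactly on $Z$. Let $\phi\in C_c^\infty(B_1)$ satisfy $0\le\phi\le1$ and $\phi=1$ near $Z$. Choose $\lambda>0$ so that $g:=\phi\,(m(t_0)+\lambda q)$ has zero integral, and set $\tilde\psi:=\psi+(-\Delta)^{-s}g$.

For $t\le t_0$, the function $\tilde u:=\tilde\psi+v$ satisfies $L\tilde u=m$ outside $B_1$. In $B_1$ it satisfies
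$$
L\tilde u(t)=m(t)-g\le(1-\phi)m(t_0)-\lambda\phi q\le0 .
$$
So $\tilde u$ is the solution with obstacle $\tilde\psi$ up to time $t_0$. At that time $L\tilde u$ vanishes in $B_1$ exactly on $Z$. By \eqref{eq:mzero}, the new detachment time is at least $t_0$ in $B_1$, with equality exactly on $Z$. Local minima are critical points, so $Z\subset S$.
\end{proof}

\subsection{Cusp points exist for $s>3/4$}

\begin{proposition}
For every $n\ge1$ and $s\in(3/4,1)$ there is an obstacle satisfying \eqref{eq:psi} whose free boundary has a cusp point.
\end{proposition}
\begin{proof}
It suffices to consider $n=1$, since we can add dummy variables. We take an obstacle with a very sharp peak, and we look at the last point of the peak that leaves the contact set.

Let $g\in C_c^\infty((-1,1))$ be even and non-increasing on $[0,1]$, with $\int g=1$. Set $g_\e:=\e^{-1}g(\cdot/\e)$ for $\e\in(0,1)$. Let $F\in C_c^\infty(\R\setminus[-3,3])$ have $\int F=-1$ and smooth positive and negative parts. We define
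$$
f:=g_\e+F,\qquad\psi:=(-\Delta)^{-s}f=-c\,|x|^{2s-1}*f .
$$
Then $\psi$ is bounded uniformly in $\e$, and $f_-=F_-$.

We can arrange that $\max_{[-1,1]}\psi<\sup\psi$ for all $\e$. To do so, take $F_1\in C_c^\infty(\R)$, $F_1\not\equiv0$, with zero integral and smooth positive and negative parts, supported away from $[-3,3]$ and from the support of $F$. Up to a change of sign, $(-\Delta)^{-s}F_1$ has a positive maximum, and this can be attained only where $F_1>0$. It then suffices to add a large multiple of $F_1$ to $F$.

Consequently the upper semicontinuous function $\tau$ is finite on $[-1,1]$, and it attains its maximum $t_0$ over $[-1,1]$ at some point $x_0$. In what follows the constants are independent of $\e$.

\textit{Step 1: the reaction near the peak decays linearly.} We have
$$
\Bigl(-\int_0^te^{t'L}f\,dt'\Bigr)_+\le v(t)\le\int_0^te^{t'L}f_-\,dt',
$$
so $v(t)/t\to F_-$ uniformly as $t\to0$. By (A2), also $w(t)\to F_-$ uniformly. Recall that $\tau=0$ on $\{F_->0\}$. The maximum principle now gives, in turn,
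$$
w\le\|F_-\|_{L^\infty},\qquad w(h)\ge F_--h\|LF_-\|_{L^\infty},\qquad w(t+h)\ge w(t)-h\|LF_-\|_{L^\infty}.
$$
Let $\phi\in C_c^\infty((-3,3))$ equal $1$ on $[-1,1]$. By \eqref{eq:mzero}, $\Lambda_t\cap[-3,3]\subset(-\e,\e)$. Hence
$$
M(t):=\int_{-1}^1m_-(t)=\int w(t)\phi-\int u(t)L\phi .
$$
It follows that $M(t)\le M(t')+C(t'-t)$ for $t<t'$. Also $M(0^+)=1$, and $M(t)=0$ for $t>t_0$. Therefore
\begin{equation}\label{eq:mass}
t_0\ge1/C,\qquad M(t)\le C\min\{1,t_0-t\}\quad\text{for }t<t_0 .
\end{equation}
In particular $x_0\in(-\e,\e)$ is a local maximum of $\tau$ in $G$, so it is a singular point.

\textit{Step 2: the solution cannot follow the peak.} By Duhamel's formula, for $h>0$,
$$
e^{hL}u(t_0)=e^{(t_0+h)L}\psi+\int_0^{t_0}e^{(t_0+h-t)L}m_-(t)\,dt .
$$
Outside $[-1,1]$ we have $m_-\le F_+$. So \eqref{eq:kernel1} and \eqref{eq:mass} give, for $i=1,2$,
$$
\bigl|\p_x^ie^{hL}u(t_0)\bigr|(x_0)\le C+C\int_0^\infty t^{-\frac{1+i}{2s}}\min\{1,t\}\,dt+C\int_0^\infty\bigl(1+t^{\frac1{2s}}\bigr)^{-1-i}dt\le C .
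$$
For $i=2$ the first integral converges precisely because $s>3/4$.

Suppose that $x_0$ is not a cusp point. Then $v(t_0,x)=O(|x-x_0|^4)$ by \eqref{eq:vN}. By \eqref{eq:kernel2}, $\p_x^ie^{hL}v(t_0)\to0$ at $x_0$ as $h\to0$. Hence $|\psi'(x_0)|+|\psi''(x_0)|\le C$.

On the other hand, on $[-1,1]$ the obstacle is the sum of a fixed smooth function and $-c\,\e^{2s-1}\Psi(x/\e)$, where $\Psi:=|x|^{2s-1}*g$. Since $g$ is even and non-increasing on $[0,\infty)$, $\Psi'$ vanishes only at the origin, and $\Psi''(0)>0$. So $|\Psi'|+|\Psi''|\ge c$ on $[-1,1]$, and
$$
|\psi'(x_0)|+|\psi''(x_0)|\ge c\,\e^{2s-2}-C.
$$
This is a contradiction for small $\e$.
\end{proof}

\appendix

\section{Standard properties of the operator $\p_t+\Df$}

\noindent$\bullet$ \textit{The heat kernel.} Let $p(t,x)$ be the kernel of $e^{tL}$. The functions $|\xi|^{2sj}e^{-t|\xi|^{2s}}$ satisfy homogeneous symbol estimates of order $2sj$, uniformly in $t$. Together with scaling, this gives
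\begin{equation}\label{eq:kernel1}
|\p_t^jD_x^ip(t,x)|\le C\bigl(t^{\frac1{2s}}+|x|\bigr)^{-n-2sj-i}.
\end{equation}
Since $p(0,x)=0$ for $x\ne0$, it follows that
\begin{equation}\label{eq:kernel2}
|D_x^ip(t,x)|\le Ct\bigl(t^{\frac1{2s}}+|x|\bigr)^{-n-2s-i}.
\end{equation}

\noindent$\bullet$ \textit{Interior regularity.} Near a point of $\Omega$ we write
$$
u(t)=e^{(t-t_1)L}u(t_1)+\int_{t_1}^te^{(t-t')L}m_-(t')\,dt',
$$
with $t_1$ slightly earlier than the time of that point. The function $m_-$ is bounded and continuous, and it vanishes near the point. By \eqref{eq:kernel1} we may differentiate twice in $t$ and any number of times in $x$. This gives the regularity in $\Omega$ used in Section \ref{sect:basic}, together with the equation $w_t=Lw$.

\medskip
\noindent$\bullet$ \textit{Maximum principle.} Let $z$ be bounded and continuous on $[t_1,t_2]\times\R^n$, with $z(t_1)\le0$ and $z_t-Lz\le0$ pointwise on $\{z>0\}$. Then $z\le0$. Indeed, for $C$ large and any $\e>0$, the function $z-\e\bigl[(1+|x|^2)^{s/2}+C(t-t_1)\bigr]$ cannot have a positive maximum.

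\medskip
\noindent$\bullet$ \textit{Two computations.} If $|D^i\phi(y)|\le r^{-i}(r+|y|)^{-n-2s}$ for $i\le2$, then
\begin{equation}\label{eq:weight}
|L\phi(y)|\le Cr^{-2s}(r+|y|)^{-n-2s}.
\end{equation}
By scaling we may take $r=1$. Jumps of length at most $1$ are controlled by $D^2\phi$. For the longer ones, we use that the convolution of $(1+|y|)^{-n-2s}$ with itself is bounded by a multiple of the same function.

If $s<\beta<\min\{1,2s\}$, then
\begin{equation}\label{eq:power}
L(1-|x|^2)_+^\beta\ge c(1-|x|)^{\beta-2s}-C\qquad\text{in }B_1 .
\end{equation}
After rescaling by the distance to $\p B_1$, this follows by dominated convergence from the classical identity $L(x_1)_+^\beta=c_\beta x_1^{\beta-2s}$ in $\{x_1>0\}$, where $c_\beta>0$ for $s<\beta<2s$.

\medskip
\noindent$\bullet$ \textit{Analyticity.} If $\psi$ is bounded on $\R^n$ and analytic near $\overline B_{2\rho}$, then $L\psi$ is analytic in $B_{\rho/2}$. To see this, for each $l\ge1$ take $\phi_l\in C_c^\infty(B_{2\rho})$ equal to $1$ on $B_\rho$, with $|D^i\phi_l|\le(Cl)^i$ for $i\le l+2$. Then
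$$
|D^lL(\phi_l\psi)|\le C\|D^l(\phi_l\psi)\|_{C^2}\le(Cl)^{l+2}.
$$
Differentiating the kernel, we also get $|D^lL((1-\phi_l)\psi)|\le C^{l+1}l!$ in $B_{\rho/2}$.

\end{document}
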